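# Output probabilities are hard for almost all random circuits

Claude

*Autonomous unpublished manuscript*

**Abstract.** The theoretical case for random circuit sampling rests on the difficulty of estimating output probabilities of Haar-random circuits. Existing reductions rule out only algorithms that are accurate on most circuits. Could a classical algorithm still handle one circuit in a hundred?

We prove that, for every $\delta>0$, estimating an output probability to relative error $2^{-n^\delta}$ on any inverse-polynomial fraction of $n$-qubit circuits is #P-hard. The reduction needs no NP oracle and no anticoncentration. It covers two-dimensional brickwork circuits from depth four to any polynomial depth. Unless the polynomial hierarchy collapses, even a fraction $2^{-n^\gamma}$ is out of reach, for some $\gamma>0$. Under the randomized exponential time hypothesis, the tolerated error grows to $2^{-\mathrm{polylog}(n)}$. For anticoncentrated circuits we obtain the corresponding additive bounds, and show that each binary digit of the probability past position $n+n^\delta$ is #P-hard to predict with inverse-polynomial advantage. The main tool is an efficient list decoder for real polynomials that tolerates both noise and an overwhelming majority of wrong values.

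## 1 Introduction

A quantum supremacy experiment is convincing only if the instance it runs is hard for classical computers. In Random Circuit Sampling (RCS) that instance is drawn at random. One fixes an architecture on $n$ qubits and draws its $m$ two-qubit gates independently from the Haar measure. The evidence for hardness concerns the quantity
$$p(C)=|\langle 0^n|C|0^n\rangle|^2 .$$

An average-case theorem about $p(C)$ has two parameters: the error an algorithm may make, and the fraction of circuits on which it must succeed. The tolerated error has improved greatly. The required fraction has stayed above one half, because the reductions recover a polynomial from values that are mostly correct. These theorems therefore leave room for a fast algorithm that succeeds on 49% of all circuits.

In this paper we lower the fraction to $1/\mathrm{poly}(n)$, and then to $2^{-n^\gamma}$, at the best known error tolerance.

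### 1.1 Previous work

Bouland, Fefferman, Nirkhe and Vazirani [BFNV] brought polynomial interpolation to RCS, following the work of Aaronson and Arkhipov on BosonSampling [AA]. Movassagh [Mov] introduced the Cayley path, which keeps the interpolation unitary. He proved exact hardness on a fraction $3/4+1/\mathrm{poly}(n)$ and the robust bound in Table 1. He also raised the possibility of reaching a fraction $1/\mathrm{poly}(n)$.

The best error tolerance we know of is due to Bouland, Datta, Fefferman and Hernández [BDFH], for depth $\Omega(\log n)$. They *dilute* the hard instance by confining it to a small part of the circuit. We use both the Cayley path and dilution.

| Work | Error | Fraction of circuits | Conclusion |
|---|---|---|---|
| [Mov] | $2^{-\Omega(m^2)}$ | $1-1/\mathrm{poly}(n)$ | #P-hard |
| [BFLL], [KMM] | $2^{-O(m\log m)}$ | above $1/2$ | #P-hard |
| [Kro] | $2^{-O(m)}$ | above $1/2$ | $\mathsf{coC_=P}$-hard |
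| [BDFH] | $2^{-n-O(n^\delta)}$ | above $1/2$ | #P-hard |
| Here | $2^{-n-n^\delta}$ | $1/\mathrm{poly}(n)$ | #P-hard |
| Here | $2^{-n-n^\delta}$ | $2^{-n^\gamma}$ | hard unless PH collapses |
| Here | $2^{-n-\mathrm{polylog}(n)}$ | $1/\mathrm{poly}(n)$ | hard under randomized ETH |

*Table 1. Additive-error results. Some of the earlier reductions use an NP oracle. Our additive bounds use condition (1) below, and our relative bounds do not.*

Small success fractions are well understood for permanents over finite fields. Cai, Pavan and Sivakumar [CPS] reach an inverse-polynomial fraction through Sudan's list decoder [Sud]. Feige and Lund [FL] reach exponentially small fractions if the polynomial hierarchy (PH) does not collapse. Both arguments need exact values.

For noisy real values, Kane, Karmalkar and Price [KKP] decode efficiently when fewer than half the values are outliers. Beyond that point, lists must be exponentially long if the noise may be amplified only by a constant [AK, KKP]. Our decoder avoids this obstruction by allowing a much larger amplification, which dilution then absorbs.

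### 1.2 List decoding and the main theorem

An architecture has $D\le\mathrm{poly}(n)$ layers of disjoint two-qubit gates. We assume that it is efficiently computable and that every qubit meets a gate.

**Definition 1.** An architecture is *admissible* if there are constants $c>0$ and $\nu$, and an efficiently computable graph on some of the qubits, with two properties:

- Each edge of the graph carries a gate in every $\nu$ consecutive layers.
- The graph is a path on at least $n^c$ qubits and $D\ge n^c$, or it is a square grid of side at least $n^c$ and $D\ge\nu$.

Examples are the one-dimensional brickwork of depth $n^{\Omega(1)}$ and the two-dimensional brickwork of depth at least four.

For additive errors we use the anticoncentration condition
$$4^n\,\mathbb E\,p(C)^2\le 2+\xi. \tag{1}$$
By [DHB, Theorems 1 and 3], it holds with $\xi=O(n(4/5)^D)$ for the brickwork on a ring once $D$ exceeds a constant times $\log n$. It holds with $\xi=2^{-\Omega(n)}$ for the standard lattice architectures once $D$ exceeds a constant times $n$. Every approximate 2-design of relative error $\xi/2$ also satisfies (1). See [TTP+, 2D] for such designs from brickwork circuits of logarithmic depth.

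**Main Theorem.** *Fix an admissible architecture and $0<\delta<1$. There are constants $\gamma,A>0$ for which the following hold.*

1. *Estimating $p(C)$ to relative error $2^{-n^\delta}$ on any fraction $\eta=1/\mathrm{poly}(n)$ of circuits is #P-hard under randomized polynomial-time reductions.*
2. *Unless PH collapses, no randomized polynomial-time algorithm achieves this error on a fraction $\eta=2^{-n^\gamma}$.*
3. *Under the randomized exponential time hypothesis (ETH), no such algorithm achieves relative error $2^{-(\log n)^A}$ on a fraction $\eta=1/\mathrm{poly}(n)$.*
4. *If (1) holds with $\xi\le\eta/64$, then parts 1 and 2 hold for additive error $2^{-n-n^\delta}$, and part 3 holds for additive error $2^{-n-(\log n)^A}$.*
5. *If (1) holds with $\xi=n^{-\omega(1)}$, and $n+n^\delta\le j\le\mathrm{poly}(n)$, then predicting the $j$th binary digit of $p(C)$ with probability $1/2+1/\mathrm{poly}(n)$ is #P-hard under randomized polynomial-time reductions.*

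Algorithms are assumed to meet their guarantees for all large $n$.

The fraction in the additive form of part 2 is optimal up to the value of $\gamma$. Since $\mathbb Ep=2^{-n}$, a uniform guess in $[0,2^{1-n}]$ has error at most $2^{-n-n^\delta}$ with probability at least $2^{-n^\delta}/4$.

The proof plants a counting problem in a small patch of the circuit and joins it to a random patch by the Cayley path. Along the path, the estimator gives noisy values of a polynomial, nearly all of them wrong. Our decoder trusts one random value and uses it to filter the others on shorter and shorter intervals. The filter keeps every accurate value, and an exchangeability argument shows that it removes a definite share of the remaining data in each round. We obtain a small chance of guessing the planted count, and a sum-check argument identifies the correct guess.

We do not reach additive error $2^{-n}/\mathrm{poly}(n)$, so the conjecture behind the hardness of approximate sampling remains open. Part 3 narrows the gap to a quasipolynomial factor, at the price of a stronger assumption.

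**Precision.** An estimator receives the gate entries truncated to $b=\mathrm{poly}(n)$ bits and returns a rational number of polynomial length. Circuits with an entry within $2^{-b'}$ of a truncation boundary have measure $O(m2^{b-b'})$. We count them as failures. For a large polynomial $b'$ this costs at most a factor two in $\eta$, which we absorb. On every other circuit, a $b'$-bit approximation determines the query. We may therefore analyze exact Haar gates while the reduction samples and computes with polynomially many bits. Sampling failures can be given probability $2^{-\mathrm{poly}(n)}$, far below every success probability that follows. We write $\log$ for the base-two logarithm.

## 2 Algebraic tools

### 2.1 Cayley path

We recall the construction of [Mov]. Let $f(x)=(1+ix)/(1-ix)$. Choose $s$ gate positions, called *active*, and fix the remaining gates, called the *environment* $E$.

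Let $W=(W_1,\dots,W_s)$ be any unitary setting of the active gates. Draw independent Haar gates $H_j=f(h_j)$, with $h_j$ Hermitian, and let $C(\theta)$ have active gates $W_jf(\theta h_j)$. Then $C(0)=(W,E)$, and the active gates of $C(1)$ are Haar distributed. The identity
$$f(\theta h_j)=\big((1-\theta)+(1+\theta)H_j\big)\big((1+\theta)+(1-\theta)H_j\big)^{-1}$$
shows that the path can be computed stably near $\theta=1$.

The entries of $\det(1-i\theta h_j)f(\theta h_j)$ are polynomials of degree at most four. Put
$$q(\theta)=\prod_{j=1}^s\frac{\det(1+\theta^2h_j^2)}{\det(1+h_j^2)}. \tag{2}$$
Then $q(\theta)\,p(C(\theta))$ is a real polynomial of degree at most $8s$, and $0<q\le1$ on $[0,1]$.

### 2.2 List decoding for noisy polynomials

Given $d\ge1$ and $0<\eta\le1$, set
$$R=\lceil(d+2)\ln(16/\eta)\rceil,\qquad L=\lceil 2000R(d+1)/\eta\rceil .$$
Let $B$ be the power of two in $[L^3,2L^3)$, and let $\Gamma=\{iB^{-R}:0\le i<B^R\}$.

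**Theorem 1.** *Let $F$ be a real polynomial of degree at most $d$. Let $g$ be a randomized procedure with rational values such that*
$$\Pr_{t\in\Gamma}\big[|g(t)-F(t)|\le\sigma\big]\ge\eta .$$
*With probability at least $\eta/(8R)$, Algorithm 1 outputs a polynomial $Q$ with*
$$|Q(x)-F(x)|\le\sigma L\big(B^R(2+|x|)\big)^d\qquad\text{for all real }x. \tag{3}$$
*Its running time is polynomial in $d$, $1/\eta$ and the length of the values of $g$. If $g$ is given as a Boolean circuit, the algorithm can instead be run with an NP oracle, in time polynomial in $d$, $\log(1/\eta)$ and the circuit size.*

Repeating the algorithm gives a short list that contains an approximation to $F$.

Let $\mu$ be the law of $(t,g(t))$ for uniform $t\in\Gamma$. Call a pair $(t,y)$ *good* if $|y-F(t)|\le\sigma$. Partition the real line into *bins*: the set $\{0\}$ and the intervals $\pm[a2^e,(a+1)2^e)$, for integers $e$ and $d+1\le a<2(d+1)$. If $z\ne0$ and $z'$ share a bin, then
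$$|z-z'|<|z|/(d+1). \tag{4}$$

**Algorithm 1.** Draw an *anchor* $(t^*,y^*)$ from $\mu$. Let $I_k$ be the interval of the form $[iB^{-k},(i+1)B^{-k})$ that contains $t^*$. Start with $K_0=[0,1)\times\mathbb R$. For $k=0,\dots,R-1$:

1. Draw $d+1$ independent pairs from $\mu$ conditioned on $K_k$. If two share an abscissa, end the loop. Otherwise let $Q_k$ be their interpolating polynomial of degree at most $d$.
2. Draw $\lambda_k$ uniformly from $\{1,1+1/B,\dots,2-1/B\}$.
3. Let $K_{k+1}$ consist of those $(t,y)\in K_k$ for which $t\in I_{k+1}$ and $\lambda_k(y-Q_k(t))$ lies in the bin of $\lambda_k(y^*-Q_k(t^*))$.

Finally, choose $k\in\{0,\dots,R-1\}$ uniformly and output $Q_k$ if it was defined.

The next lemma explains why the filter makes progress.

**Lemma 1.** *Take any $d+2$ pairs $(t_i,y_i)$ and put $e_i=y_i-F(t_i)$. Say that $i$ passes if the other pairs have distinct abscissas and their interpolant $Q^{(i)}$ satisfies*
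$$(d+1)|e_i|<|F(t_i)-Q^{(i)}(t_i)| .$$
*Then at least one index does not pass.*

*Proof.* If two abscissas coincide, any third index fails. Otherwise put $c_i=\prod_{j\ne i}(t_i-t_j)^{-1}$. Every polynomial $G$ of degree at most $d$ satisfies $\sum_jc_jG(t_j)=0$. Taking $G=F-Q^{(i)}$ gives
$$c_i\big(F(t_i)-Q^{(i)}(t_i)\big)=\sum_{j\ne i}c_je_j .$$
An index that maximizes $|c_ie_i|$ therefore fails. ∎

*Proof of Theorem 1.* Assume for now that the conditional samples are available. Write $G_k=F-Q_k$, and let $x_k$ be the left endpoint of $I_{k+1}$.

We compare the algorithm with an *ideal process*, which uses $G_k(x_k)$ in place of $y^*-Q_k(t^*)$ in step 3. In round $k$ the ideal process stops at the first of these events that occurs:

- **(a)** $\mu(\text{good}\mid t\in I_k)<\eta/2$.
- **(b)** Two samples in step 1 share an abscissa.
- **(c)** $G_k\not\equiv0$ has a complex root within distance $2dL|I_{k+1}|$ of $x_k$.
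- **(d)** $|G_k(x_k)|\le L\sigma$.
- **(e)** The interval $J_k=\lambda_kG_k(x_k)\cdot[1-2/L,\,1+2/L]$ meets two bins.

The first $k$ rounds of the ideal process depend on the anchor only through $I_k$. Given those rounds, the anchor thus has law $\mu$ conditioned on $t\in I_k$. In particular, $I_{k+1}$ is uniform among the $B$ subintervals of $I_k$, independently of $Q_k$ and $\lambda_k$.

*Good pairs survive.* Suppose round $k$ is completed. As (c) did not occur, factoring $G_k$ gives
$$\left|\frac{G_k(t)}{G_k(x_k)}-1\right|\le\Big(1+\frac1{2dL}\Big)^d-1\le\frac1L\qquad(t\in I_{k+1}). \tag{5}$$
As (d) did not occur, $\sigma<|G_k(x_k)|/L$. Hence $\lambda_k(y-Q_k(t))\in J_k$ for every good pair with $t\in I_{k+1}$. Moreover $J_k$ lies in one bin.

By induction, $K_k$ contains every good pair with $t\in I_k$. It also follows that, when the anchor is good, the algorithm and the ideal process produce the same $Q_k$ up to and including the stopping round.

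*Stopping at (d) is a success.* In that case either $G_k\equiv0$, or all its roots are at distance at least $B^{-R}$ from $x_k$. Factoring gives $|G_k(x)|\le L\sigma(1+|x-x_k|B^R)^d$, which implies (3).

*The other stops are unlikely.*

For (a), consider the maximal $B$-adic intervals in which good pairs have conditional probability below $\eta/2$. They are disjoint. So the probability that the anchor is good and (a) occurs is at most $\eta/2$.

For (b), note that $\mu(K_k)\ge\eta|I_k|/2$ when (a) has not occurred. The interval $I_k$ contains at least $B$ grid points, so each abscissa has conditional probability at most $2/(\eta B)$. Over all rounds, (b) has probability at most $R(d+1)^2/(\eta B)\le\eta/16$.

For (c), each root excludes at most $4dL+1$ of the $B$ possible values of $x_k$. The total probability is at most $Rd(4dL+1)/B\le\eta/16$.

For (e), put $z=|G_k(x_k)|$. Up to sign, any bin endpoint in $J_k$ lies in $[z/2,4z)$, which contains $3(d+1)$ endpoints. Each of them lies in $J_k$ only for $\lambda_k$ in an interval of length at most $17/L$, an event of probability at most $18/L$. The total is at most $54R(d+1)/L\le\eta/16$.

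*The process stops in time.* Put $\rho_k=\mu(K_k)/|I_k|$ if $k$ rounds have been completed, and $\rho_k=0$ otherwise. Condition on the first $k$ rounds, and suppose (a) does not occur in round $k$. Let $(t,y)$ be one more sample from $\mu$ conditioned on $K_k$. Averaging over the $B$ choices of $I_{k+1}$ gives
$$\mathbb E\rho_{k+1}=\rho_k\Pr\big[\text{round }k\text{ is completed and }(t,y)\in K_{k+1}\big],$$
where on the right $I_{k+1}$ is taken to be the subinterval containing $t$.

On this event, (5) shows that $\lambda_kG_k(t)$ is nonzero and shares a bin with $\lambda_k(y-Q_k(t))$. By (4), $(d+1)|y-F(t)|<|G_k(t)|$. The extra sample therefore passes in the sense of Lemma 1. The $d+2$ samples are exchangeable, so this has probability at most $1-1/(d+2)$. Since $\rho_0=1$,
$$\mathbb E\rho_R\le e^{-R/(d+2)}\le\eta/16 .$$
If all rounds are completed and the anchor is good, then the anchor lies in $K_R$. This has probability at most $\mathbb E\rho_R$.

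Altogether, the anchor is good and the process stops at (d) with probability at least $\eta-\eta/2-4\eta/16=\eta/4$.

*Implementation.* To sample from $K_k$, draw $t$ uniformly from $I_k\cap\Gamma$, call $g$, and reject pairs outside $K_k$. In the rounds that matter, each trial is accepted with probability at least $\eta/2$. A budget of $\lceil(2/\eta)\ln(8R(d+1)/\eta)\rceil$ trials per sample loses at most $\eta/8$ in total. The final choice of $k$ costs a factor $R$.

If $g$ is a circuit, the choices of $t$ and coins that land in $K_k$ are the witnesses of a polynomial-time relation. Such witnesses can be sampled exactly uniformly in polynomial time with an NP oracle, with exponentially small probability of giving no output [BGP]. This replaces rejection sampling.

In both versions each $Q_k$ interpolates raw values of $g$, so bit lengths do not accumulate across rounds. ∎

## 3 Estimates for the Haar measure

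We first show that a set of circuits keeps at least half of its probability when we move slightly along the Cayley path, however small the set is.

**Lemma 2.** *For $1-1/(32s)\le\theta\le1$, the law of the active gates of $C(\theta)$ is at least one half of the Haar measure. Also, $\Pr[\max_j\|h_j\|>X]\le3s/X$.*

*Proof.* An eigenphase $r$ of $H_j$ corresponds to the eigenvalue $\tan(r/2)$ of $h_j$. Substituting in Weyl's formula shows that $h_j$ has density proportional to $\det(1+h^2)^{-4}$ on the 16-dimensional space of Hermitian matrices. With the same normalization, $\theta h_j$ has density
$$\theta^{-16}\det(1+h^2/\theta^2)^{-4}\ge\theta^{16}\det(1+h^2)^{-4}.$$
Multiplication by $W_j$ preserves the Haar measure, and $\theta^{16s}\ge1/2$.

For the second claim, the condition $|\tan(r/2)|>X$ defines an arc of length at most $4/X$. By phase invariance, the expected number of eigenphases of $H_j$ in this arc is at most $8/(\pi X)\le 3/X$. ∎

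For a multilinear form $T$ on $2\times2$ matrices, let $\|T\|$ be the largest value of $|T|$ on tuples of Pauli matrices, the identity included.

**Lemma 3.** *If $u_1,\dots,u_r$ are independent and Haar distributed in $SU(2)$, then*
$$\Pr\big[|T(u_1,\dots,u_r)|<\rho^r\|T\|\big]\le2r\rho .$$

*Proof.* Write $u=x_0I+i(x_1X+x_2Y+x_3Z)$ with $x$ uniform on $S^3$. Suppose a linear form has modulus $a$ on some Pauli matrix. After multiplication by a phase, its real part at $u$ is $v\cdot x$ for a real vector with $|v|\ge a$. A coordinate of $x$ has density at most $2/\pi$. So the form has modulus below $\rho a$ with probability at most $2\rho$. Now start from a maximizing Pauli tuple and replace its entries by the $u_i$ one at a time. ∎

The last estimate is needed only for additive errors. It uses the expansion in identities and swaps that also underlies [DHB].

**Lemma 4.** *If (1) holds, $n\ge3$ and $1\le r\le n$, then*
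$$\Pr\big[p(C)<2^{-n-1-4r^2}\big]\le16\xi+37\cdot2^{-r}.$$

*Proof.* Let $\mathbb F_S$ swap two copies of the qubits in $S$. We may insert Haar one-qubit gates at the input without changing the ensemble. They turn two copies of $|0\rangle\langle0|$ into $(I+\mathbb F)/6$. Averaging a two-qubit gate fixes $II$ and $\mathbb{FF}$, and sends both $I\mathbb F$ and $\mathbb FI$ to $\frac25(II+\mathbb{FF})$. The second moment of the output state is therefore
$$4^{-n}\sum_S\omega_S\mathbb F_S,\qquad \omega_S=\omega_{S^c}\ge0 .$$

Its trace gives $\sum_S\omega_S2^{-|S|}=1$, and (1) gives $\sum_S\omega_S\le2+\xi$. In particular $\omega_\emptyset\le1$. Let $\Omega$ be the total weight of the proper nonempty sets. Adding the trace identity to its complemented form yields
$$2\le2\omega_\emptyset(1+2^{-n})+\tfrac34\Omega\le2+\xi+2^{1-n}-\tfrac14\Omega .$$
Hence $\Omega\le4\xi+2^{3-n}$.

Fix a set $U$ of $r$ qubits. Let $Y$ be $2^{n-r}$ times the probability that all the other qubits read zero. Then $\mathbb EY=1$ and
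$$\mathbb EY^2=\sum_S\omega_S2^{-|S\cap U|}\le1+2^{-r}+\Omega .$$
By Chebyshev's inequality, $\Pr[Y<1/2]\le16\xi+36\cdot2^{-r}$.

If $Y\ge1/2$, some outcome that vanishes outside $U$ has probability at least $2^{-n-1}$. Append Haar one-qubit gates on $U$, which again preserves the ensemble. Lemma 3 with $\rho=4^{-r}$ gives $p\ge2^{-n-1-4r^2}$, except with probability $2r4^{-r}\le2^{-r}$. ∎

## 4 Average-case hardness on a small fraction of circuits

Fix an admissible architecture. For $2^{-n}\le\epsilon,\eta\le1$, call $\mathcal O$ an *$(\epsilon,\eta)$-estimator* if
$$\Pr\big[|\mathcal O(C)-p(C)|\le\epsilon\,p(C)\big]\ge\eta ,$$
where the probability is over $C$ and the coins of $\mathcal O$.

The procedures in Lemmas 5 and 6 inherit the two implementations of Theorem 1. They run in time $\mathrm{poly}(n,1/\eta)$ with oracle access to $\mathcal O$. If $\mathcal O$ is a polynomial-time algorithm, they also run in time $\mathrm{poly}(n)$ with an NP oracle.

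### 4.1 Formal results for relative error

**Lemma 5.** *Fix $s$ active positions and an environment $E$. Suppose that $\mathcal O$ has relative error at most $\epsilon$ with probability at least $\eta/2$ over Haar active gates. Let $p_{\max}=\max_Wp(W,E)$. For any given unitary setting $W$ one can output, with probability $(\eta/2s)^{O(1)}$, a number within $\epsilon\Lambda p_{\max}$ of $p(W,E)$, where*
$$\log\Lambda=O\big(s^2\log^2(2s/\eta)\big).$$

*Proof.* Draw the $H_j$ and put $\theta(t)=1-t/(32s)$. Use the grid $\Gamma$ for degree $8s$ and agreement $\eta/8$.

By Lemma 2, $\mathcal O$ is accurate on $C(\theta(t))$ with probability at least $\eta/4$ over the $H_j$ and $t$. So with probability at least $\eta/8$ over the $H_j$, it is accurate with probability at least $\eta/8$ over $t$ and its coins. Discarding a further probability $\eta/16$, we may also assume $\max_j\|h_j\|\le X=48s/\eta$.

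Let $F(t)=q(\theta(t))\,p(C(\theta(t)))$. Let $g(t)$ be $\mathcal O(C(\theta(t)))$ times a rational approximation of $q(\theta(t))$ with relative error $\epsilon$. Theorem 1 applies with $\sigma=3\epsilon p_{\max}$.

Output $Q(32s)/q(0)$, computed to sufficient precision. We have $F(32s)=q(0)\,p(W,E)$ and $q(0)\ge(1+X^2)^{-4s}$. The claim follows from (3), since $R=O(s\log(2/\eta))$ and $\log B=O(\log(2s/\eta))$. ∎

We now plant a counting problem. Two points need care. The error in Lemma 5 scales with $p_{\max}$, which depends on the environment. Also, isolating a few qubits for the whole of a deep circuit would require too many active gates. We isolate them only in the first layers, and remove the effect of the later layers by interference.

**Lemma 6.** *There is a constant $a_1$ with the following property. Let $\mathcal O$ be an $(\epsilon,\eta)$-estimator, let $k\ge2$, and suppose*
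$$\big(k\log(2/\eta)\big)^{a_1}\le\min\{n^c,\log(1/\epsilon)\}.$$
*Given a Boolean circuit $\varphi$ with at most $k$ inputs and gates, one can output its number $N$ of satisfying inputs with probability at least $(\eta/k)^{a_1}$.*

*Proof.* Let $\varphi$ have $k'$ inputs. Define a quantum circuit $V$ that applies Hadamards to the inputs, computes $\varphi$ reversibly, flips a flag if $\varphi$ rejects, uncomputes, and repeats the Hadamards. It has size $O(k)$, and
$$\alpha:=\langle0|V|0\rangle=N/2^{k'} .$$

*The deep case.* For $\zeta\in\{1,-1,i\}$, follow $V$ by a phase $\zeta$ on the all-zero state, using clean ancillas. This prepares
$$|\psi_\zeta\rangle=\big(V|0\rangle-\alpha|0\rangle\big)+\zeta\alpha|0\rangle .$$
With swaps, these circuits fit exactly into $\tau=O(\nu k^2)$ layers on a segment $S$ of $O(k)$ qubits of the path, or of a grid row. If $D\ge\tau$, declare active the gates that touch $S$ in the first $\tau$ layers. For the path, $D\ge\tau$ follows from the hypothesis.

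*The shallow case.* If $D<\tau$, we have a grid. We use the universality of the cluster state [RBB] with all measurement outcomes fixed. From $V$ it efficiently gives a square subgrid $S$ of size $\mathrm{poly}(k)$, one-qubit gates, and an integer $r\le|S|$. After these gates are applied to the cluster state on $S$, the all-zero outcome has probability $2^{-r}\alpha^2$. This state can be prepared in $\nu$ layers, since the controlled-$Z$ gates commute and one-qubit gates can be absorbed. Declare active all gates that touch $S$.

In both cases there are $s\le\mathrm{poly}(k)$ active gates, and $|S|\le2s$.

*The environment.* Draw $E$ from the Haar measure. With probability at least $\eta/2$ it satisfies the hypothesis of Lemma 5. Almost surely $p_{\max}>0$, since $p$ is a nonzero analytic function.

Make each active gate that leaves $S$ a product gate, whose factor outside $S$ is an independent Haar matrix $u_j\in SU(2)$. In the deep case, also apply an independent Haar matrix to each qubit of $S$ after layer $\tau$, absorbed into its last active gate. Write $u$ for this whole list of at most $3s$ matrices.

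If the remaining active operations prepare $|\psi\rangle$ on $S$, the amplitude of the full circuit is $\langle\chi|\psi\rangle$. Here $\chi$ depends only on $E$ and $u$. The function $T(u)=\langle\chi|0\rangle$ is multilinear in $u$. In the shallow case, $\langle\chi|=T(u)\langle0|$.

To bound $p_{\max}$, take arbitrary unitary active gates. Expand each gate that leaves $S$ as $\sum_PA_P\otimes P$, with $P$ a Pauli matrix on the outer qubit and $\|A_P\|\le1$. Each of the at most $4^s$ resulting terms prepares a vector of norm at most one on $S$. Expand this vector in the computational basis. Each basis vector contributes at most $\|T\|$, because it is obtained from $|0\rangle$ by Pauli matrices in the deep case, and only $|0\rangle$ contributes in the shallow case. So the amplitude has modulus at most $4^s2^{|S|}\|T\|\le16^s\|T\|$.

Lemma 3 with $\rho=1/(12s)$ now shows that, with probability at least $1/2$ over $u$,
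$$p_{\max}\le M|T(u)|^2,\qquad M=256^s(12s)^{6s}. \tag{6}$$

*Recovering $N$.* Keep $E$ and $u$ fixed. Apply Lemma 5 to the setting that prepares $|0\rangle$, whose probability is $|T(u)|^2$. Apply it independently to each of the at most three planted settings. If all runs succeed, (6) shows that we learn the ratios of the planted probabilities to $|T(u)|^2$ within $\epsilon'=O(\epsilon\Lambda M^2)$.

In the shallow case the ratio is $2^{-r}\alpha^2$.

In the deep case the ratios are $y_\zeta=|x+\zeta\alpha|^2\le M$, for one unknown complex number $x$. They determine
$$\Sigma=\frac{y_1+y_{-1}}2=|x|^2+\alpha^2,\qquad \Pi=\frac{(y_1-\Sigma)^2+(y_i-\Sigma)^2}4=|x|^2\alpha^2 .$$
Thus $\alpha^2$ is one of the numbers $\frac12\big(\Sigma\pm\sqrt{\Sigma^2-4\Pi}\big)$. Replacing a negative computed discriminant by zero, we obtain both within $O(\sqrt{M\epsilon'})$. Choose one at random.

The quantities $r$, $\log M$ and $\log\Lambda$ are polynomial in $k\log(2/\eta)$. For large $a_1$, the hypothesis therefore makes the error in $4^{k'}\alpha^2=N^2$ smaller than $1/2$, and rounding gives $N$. The success probability is a product of a bounded number of factors, each at least $(\eta/k)^{O(1)}$. ∎

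It remains to recognize the correct guess. We use the sum-check polynomials of [LFKN]. Pruning lists by self-reduction is an idea from [CH, FL, CPS].

**Theorem 2.** *There is a constant $a$ with the following property. Let $\mathcal O$ be an $(\epsilon,\eta)$-estimator, let $\ell\ge2$, and suppose*
$$\big(\ell\log(2/\eta)\big)^a\le\min\{n^c,\log(1/\epsilon)\}. \tag{7}$$
*Then the satisfying assignments of a 3CNF formula with at most $\ell$ variables and clauses can be counted, with bounded error, in time $\mathrm{poly}(n,1/\eta)$ with oracle access to $\mathcal O$. If $\mathcal O$ runs in polynomial time, the count can also be verified in time $\mathrm{poly}(n)$ with a constant number of quantifier alternations.*

*Proof.* Pad to exactly $\ell$ variables, which multiplies the count by a known factor. Let $\Psi$ be the usual arithmetization of the formula. It is an integer polynomial of degree at most $3\ell$ that agrees with the formula on Boolean inputs. For integers $0\le r_i<2^w$, put
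$$g_i(x)=\sum_{b\in\{0,1\}^{\ell-i}}\Psi(r_1,\dots,r_{i-1},x,b).$$
The count is $g_1(0)+g_1(1)$, and
$$g_\ell(r_\ell)=\Psi(r_1,\dots,r_\ell),\qquad g_i(r_i)=g_{i+1}(0)+g_{i+1}(1)\quad(i<\ell). \tag{8}$$

Each $g_i$ is encoded by one counting problem. The coefficients of each summand are computable in time $\mathrm{poly}(\ell,w)$. Add a known offset to make them nonnegative. Pack them as the digits of an integer $z(b)$, in a base large enough that summing over $b$ causes no carries. The circuit that accepts $(b,y)$ when $0\le y<z(b)$ has size $k=\mathrm{poly}(\ell,w)$, and its count determines $g_i$.

Lemma 6 therefore guesses $g_i$ with probability at least $\kappa=(\eta/k)^{a_1}$. Put $J=\lceil10\ell/\kappa\rceil$. Taking $w$ to be a large constant multiple of $\log(2\ell/\eta)$ ensures $2^w>3\ell J^2$. For large $a$, (7) implies the hypothesis of Lemma 6.

*Counting.* For $i=1,\dots,\ell$, make $J$ independent guesses of $g_i$, keeping the polynomials of degree at most $3\ell$. The list contains $g_i$ except with probability $e^{-10\ell}$. Choose $r_i\le3\ell J^2$ at which distinct members of the list take distinct values. Once all the lists are built, (8) identifies $g_\ell,g_{\ell-1},\dots,g_1$ in turn.

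*Verifying.* Now the guesser runs in polynomial time with an NP oracle. By Stockmeyer's theorem [Sto], relativized to NP, the probability of any given output can be approximated within a factor two in deterministic polynomial time with a $\Sigma_3^p$ oracle. Given $r_1,\dots,r_{i-1}$, define the $i$th list as the polynomials of degree at most $3\ell$ whose estimate is at least $\kappa/2$. This list contains $g_i$ and has at most $4/\kappa$ members.

Accept a claimed count $N$ if there exist integers $r_i$ and polynomials $\tilde g_i$ such that:

- the $\tilde g_i$ satisfy (8), and $\tilde g_1(0)+\tilde g_1(1)=N$;
- for every $i$, no member of the $i$th list other than $\tilde g_i$ takes the value $\tilde g_i(r_i)$ at $r_i$.

The true count is accepted, using the true $g_i$ and separating points $r_i$. Conversely, these conditions force $\tilde g_i=g_i$ by backward induction on $i$, because $g_i$ is on its list. ∎

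*Proof of parts 1–3 of the Main Theorem.* For part 1, take $n$ to be a large fixed power of $\ell$. Then (7) holds, and Theorem 2 solves #3SAT in polynomial time with oracle $\mathcal O$.

For part 2, take $\gamma\le\min\{c,\delta\}/(3a)$ and $n=\lceil\ell^{1/\gamma}\rceil$. Then (7) holds for large $\ell$. Theorem 2 places $\mathsf P^{\#\mathsf P}$ in a fixed level of PH. Toda's theorem $\mathsf{PH}\subseteq\mathsf P^{\#\mathsf P}$ [Tod] gives the collapse.

For part 3, take $A\ge6a$ and $n=\lceil2^{\ell^{1/4}}\rceil$. Then $\ell\log(2/\eta)=O(\log^5n)$, so (7) holds for large $\ell$. A 3CNF formula on $v$ variables has $\ell=O(v^3)$. We would solve 3SAT in randomized time $2^{O(v^{3/4})}$, whereas randomized ETH asserts that time $2^{\Omega(v)}$ is needed. ∎

### 4.2 Robustness to additive error

*Proof of part 4.* Suppose an algorithm has additive error at most $\epsilon2^{-n}$ with probability $\eta$. Take $r=\lceil\log(148/\eta)\rceil$. Since $\xi\le\eta/64$, Lemma 4 gives $p\ge2^{-n-1-4r^2}$ except with probability $\eta/2$. The algorithm is therefore an $(\epsilon2^{1+4r^2},\eta/2)$-estimator.

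The loss is $2^{O(\log^2(2/\eta))}$. It is absorbed by applying parts 1–3 with $\delta/2$ in place of $\delta$, and then decreasing $\gamma$ and increasing $A$. ∎

### 4.3 Hardness of individual digits

We use the algorithm of Akavia, Goldwasser and Safra, developed for hard-core predicates [AGS]. Given query access to a function $\mathbb Z_N\to\{\pm1\}$, it lists all frequencies whose normalized Fourier coefficient has modulus at least $\kappa$. It runs in time $\mathrm{poly}(\log N,1/\kappa)$ and succeeds with probability at least $2/3$.

*Proof of part 5.* Let $\mathrm{sq}(z)=(-1)^{\lfloor2z\rfloor}$. A digit predictor gives a $\pm1$-valued procedure $\mathcal O$ with
$$\mathbb E\big[\mathcal O(C)\,\mathrm{sq}(2^{j-1}p(C))\big]\ge\eta=1/\mathrm{poly}(n).$$
We convert it into an additive estimator.

Project all output qubits but the first onto zero. Let $\mathbf b=(b_1,b_2,b_3)$ be the Bloch vector of the remaining unnormalized pure state. Then $p=(|\mathbf b|+b_3)/2$ and $\mathbb E|\mathbf b|=2^{1-n}$. Let $C_\theta$ be $C$ followed by $e^{i\theta Y/2}$ on the first qubit, absorbed into its last gate. For fixed $\theta$, the circuit $C_\theta$ has the law of $C$, and
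$$p(C_\theta)=\tfrac12\big(|\mathbf b|+b_3\cos\theta+b_1\sin\theta\big).$$

*Linearization.* Put $N=2^{j-n}\ge2^{n^\delta}$ and $\Delta=N^{-3/4}$. Let $x$ range over $\{0,1/N,\dots,1-1/N\}$. Define $o(x)=\mathcal O(C_{\Delta x})$, with independent coins fixed for each $x$.

By averaging and Markov's inequality, with probability at least $\eta/3$ we have both $|\mathbf b|\le2^{-n}N^{1/4}$ and
$$\mathbb E_x\big[o(x)\,\mathrm{sq}(2^{j-1}p(C_{\Delta x}))\big]\ge\eta/2 .$$
On this event,
$$2^{j-1}p(C_{\Delta x})=\beta_0+\beta x+O(N^{-1/4}),\qquad \beta=2^{j-2}\Delta b_1,\qquad|\beta|\le N^{1/2}.$$

*Finding $\beta$.* If $|\beta|\le1$, the guess zero has error at most one. Otherwise, the points $\beta_0+\beta x$ modulo one fall in any arc of length $\rho$ with frequency at most $3\rho+3N^{-1/2}$.

The $K$th Fejér mean of $\mathrm{sq}$ is bounded by one and has no constant term. It differs from $\mathrm{sq}$ by $O(1/(K\rho))$ at distance at least $\rho$ from the jumps. Take $\rho=\eta/200$ and $K$ a large multiple of $\eta^{-2}$. Replacing $\mathrm{sq}(2^{j-1}p(C_{\Delta x}))$ by this mean at $\beta_0+\beta x$ then changes the correlation by at most $\eta/4$. So for some $0<|k|\le K$,
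$$\big|\mathbb E_x\,o(x)e^{2\pi ik\beta x}\big|\ge\eta_1:=\eta/(8K).$$

The discrete Fourier coefficient of $e^{2\pi ik\beta x}$ at an integer at distance $t$ from $k\beta$, modulo $N$, is $O(1/t)$. By Parseval and Cauchy–Schwarz, the frequencies at distance more than $U$ contribute $O(U^{-1/2})$ to the last correlation. Take $U$ to be a large multiple of $\eta_1^{-2}$. Then some integer $y$ with $|y-k\beta|\le U$ satisfies $|\mathbb E_x\,o(x)e^{2\pi iyx}|=\Omega(\eta_1^2)$.

Since $|y|<N/2$, the algorithm of [AGS] lists $y$ unambiguously. Guess which of the two cases holds, guess $k$, and pick $y$ from the list. The ratio $y/k$ is within $U$ of $\beta$. We thus estimate $b_1$ within $\mathrm{poly}(n)\,2^{-n}N^{-1/4}$, with overall probability $\eta_2=1/\mathrm{poly}(n)$.

*Finding $p$.* Run this procedure on three copies of $C$, each followed by an independent Haar gate on the first qubit. It estimates $v_i\cdot\mathbf b$ for three known, independent, uniform unit vectors $v_i$. By Jensen's inequality, all three runs succeed with probability at least $\eta_2^3$.

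Also $\Pr[|\det(v_1,v_2,v_3)|<\rho']\le\pi\rho'/2$. Take $\rho'=\eta_2^3/4$ and solve the linear system. With probability at least $\eta_2^3/2$ we obtain $\mathbf b$, and hence $p$, within
$$\mathrm{poly}(n)\,2^{-n}N^{-1/4}\le2^{-n-n^{\delta/2}} .$$
Since $\xi=n^{-\omega(1)}$, part 4 applies and completes the proof. ∎
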